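\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\Notind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\mathchardef
\nn="3236\hss$#1\nn$\kern1.4\wd0\hss}\hbox to 0pt{\hss$#1\mid$\hss}\lower.9\ht0
\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\def\nind{\mathop{\mathpalette\Notind{}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
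\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\acleq}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}

\title{Growth constants of oligomorphic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_n$ be the number of orbits of an oligomorphic permutation group on $n$-element sets. We prove that $\lim f_n^{1/n}$ always exists in $[1,\infty]$, answering a question of Cameron. For primitive groups we show that the three smallest values of this limit are $1$, $2$ and $2.483\ldots$, and that exactly two closed groups of countable degree have the value $2$, as predicted by Simon. Both results come from the triviality of indiscernible sequences in monadically NIP theories, used over finite sets; the first also uses the triviality of forking. We also show that the set of all growth constants is not well ordered.
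\end{abstract}
\maketitle

\section{Introduction}

A permutation group $G$ on an infinite set is \emph{oligomorphic} if, for every $n$, the number $f_n=f_n(G)$ of its orbits on $n$-element sets is finite. The sequences $(f_n)$ were first investigated by Cameron and Macpherson \cite{Cam76,Mac85,Cam90}. In all known examples they grow smoothly, and Cameron asked whether the limits measuring their growth always exist and which values these take (see \cite[Chapter 3]{Cam90} and \cite{Cam00}).

For polynomial growth, smoothness was established by Falque and Thi\'ery \cite{FT}. Braunfeld \cite{Bra22} treated subexponential growth, building on \cite{Lac92,Sim18}, and posed the problem of describing the exponential range. There the relevant limit is the \emph{growth constant}
\[
 \gamma(G):=\lim_{n\to\infty}f_n(G)^{1/n}.
\]
Bodor \cite{Bod25} proved that it exists when $f_n$ has no lower bound $2^n/p(n)$ with $p$ a polynomial, by classifying all such groups. At the other end, it is infinite when the associated theory is not monadically NIP \cite{BL21}. The range in between contains the groups of tree-like structures \cite{Cam87}.

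We first show that $\gamma(G)$ exists in $[1,\infty]$ for every oligomorphic group (Theorem~\ref{thm:limit}). We make no claim about the convergence of $f_{n+1}/f_n$.

Next we consider primitive groups. By Cameron \cite{Cam76}, five closed groups of countable degree are \emph{highly homogeneous}, i.e.\ have $f_n=1$ for all $n$. Macpherson \cite{Mac85} showed that every primitive group which is not highly homogeneous grows at least exponentially. The base was improved by Merola \cite{Mer01} and Simon \cite{Sim18}, and Braunfeld \cite{Bra22} reached the optimal value $2$, which is attained by the dense local order $S(2)$. In the introduction of \cite{Sim18}, Simon predicted that $S(2)$ and its reduct allowing reversal are the only primitive examples with base $2$, and that the next value is the growth constant $\tau=2.483\ldots$ of unlabelled binary trees. We prove both statements (Theorem~\ref{thm:primitive}).

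One of our tools is Chernikov's theorem that forking in monadically NIP theories satisfies Baldwin--Shelah triviality over arbitrary sets \cite{Che26}. For counting orbits it is essential that the base may be finite, since there are then only finitely many types over it. Along totally indiscernible sequences we apply this theorem directly. Along the other indiscernible sequences we use indiscernible triviality, as its proof also does, to produce a singleton contradicting dp-minimality (Lemma~\ref{lem:transfer}). The outcome is that any twelve terms surrounding an interval of the sequence make the inside independent of the outside (Theorem~\ref{thm:local}). This leads to a decomposition over finite sets (Theorem~\ref{thm:decomp}), which extends Lachlan's decomposition in the monadically stable case \cite{Lac92}.

Finally, the growth constants below $2$ form an increasing sequence \cite{Bod25}. In Section~\ref{sec:example} we give an infinite decreasing sequence of growth constants.

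\section{Preliminaries}

\subsection{Growth}

Given an oligomorphic group $G$, we name each orbit on tuples by a relation. The resulting theory $T$ is $\omega$-categorical, and $f_n$ is the number of orbits of $\Aut(\M)$ on the $n$-element subsets of a monster model $\M\models T$. The group is primitive if and only if $\M$ has no nontrivial invariant equivalence relation. If $G$ is closed and has countable degree, it is the automorphism group of the countable model of $T$. The theory is \emph{monadically NIP} if all expansions of its models by unary predicates are NIP.

\begin{fact}\label{fact:growth}
\begin{enumerate}
\item The sequence $(f_n)$ is nondecreasing \cite[Section 3.1]{Cam90}.
\item If $T$ is not monadically NIP, then $f_n\geq\lfloor n/k\rfloor!$ for some $k$ and all large $n$ \cite[Theorem 1.2]{BL21}.
\item If $T$ is stable, then $f_n^{1/n}$ tends to $1$ or to $\infty$ \cite[Theorem 1.1]{Bra22}.
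\item If $G$ is primitive and $f_n^{1/n}\to1$, then $G$ is highly homogeneous \cite{Mac85}.
\end{enumerate}
\end{fact}

Except in Theorems~\ref{thm:limit} and~\ref{thm:primitive} and in Section~\ref{sec:example}, we assume that \emph{$T$ is $\omega$-categorical and monadically NIP}.

The letter $e$ denotes a finite tuple from $\M^{\mathrm{eq}}$, and $\code{C}$ is the code of a definable set $C$. We write $z\equiv^s_e z'$ if $z,z'$ have the same \emph{strong type} over $e$, i.e.\ the same type over $\acleq(e)$. By $\omega$-categoricity there are finitely many strong types over $e$ of each finite length, and each is a definable set. Moreover, on finite tuples $\equiv^s_e$ is the transitive closure of the relation of lying on a common $e$-indiscernible sequence. Indeed, this closure is definable and has boundedly many classes, hence finitely many.

\subsection{Indiscernibles and forking}

Unless stated otherwise, sequences are indexed by subsets of $\R$ without endpoints, and their terms may be infinite tuples. We write $I_O$ for the restriction of $I$ to the indices in $O$. \emph{Extracting} refers to the usual application of Ramsey's theorem and compactness. In particular, sequences which are mutually indiscernible over $F$ can be moved over $F$ so as to become mutually indiscernible over any given small set.

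A singleton $c$ \emph{cuts} an indiscernible sequence $I$ if $I$ is not indiscernible over $c$. The \emph{region} $\Reg(I)$ is the set of singletons which cut $I$.

\begin{fact}[{\cite[Theorem 1.1]{BL25}, see also \cite{Blu11}}]\label{fact:mnip}
Let $I=(x_t)$ be indiscernible.
\begin{enumerate}
\item (Dp-minimality) If $I,J$ are mutually indiscernible, then $\Reg(I)\cap\Reg(J)=\emptyset$.
\item (Triviality) If $B\cap\Reg(I)=\emptyset$, then $I$ is indiscernible over $B$.
\item If $I$ is indexed by $\R$ and $c$ cuts $I$, then for some $r\in\R$ the sequences $I_{<r}$ and $I_{>r}$ are mutually indiscernible over $x_rc$.
\end{enumerate}
\end{fact}

Part (3) follows from the widening property in \cite{BL25}, and in all three parts the case of infinite tuples follows from the finite case. By extracting, an $e$-indiscernible sequence is indiscernible over some finite real tuple over which $e$ is definable. So if $I$ is $e$-indiscernible in (2), then it is indiscernible over $\acleq(eB)$.

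We write $a\ind_S b$ if $\tp(a/Sb)$ does not fork over $S$. We need two consequences of Baldwin--Shelah triviality. They hold for $S\subseteq\M^{\mathrm{eq}}$, as naming imaginaries preserves monadic NIP.

\begin{fact}[{\cite[Corollary 3.11, Proposition 5.4]{Che26}}]\label{fact:forking}
Let $S$ be any small set.
\begin{enumerate}
\item If $a\ind_S c$ and $b\ind_S c$ for tuples $a,b,c$, then $ab\ind_S c$.
\item If $a\nind_S b$ and $b\nind_S c$ for singletons $a,b,c$, then $a\nind_S c$.
\end{enumerate}
\end{fact}

The following holds in any NIP theory (see \cite[Section 2.2]{Sim15} and \cite[Section 3]{HP11}), and we use it freely.

\begin{fact}\label{fact:gs}
\begin{enumerate}
\item Let $I$ be totally indiscernible. Each instance of a formula holds for boundedly many terms of $I$ or fails for boundedly many, with a bound depending only on the formula. The resulting global type $\Av(I)$ is $I$-invariant and generically stable. If $I$ is $S$-indiscernible, then it is totally indiscernible over $S$, and it remains so after appending a Morley sequence of $\Av(I)$ over $SI$.
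\item Let $q$ be generically stable and $S$-invariant. Its infinite Morley sequences over $S$ are exactly the totally $S$-indiscernible sequences with average $q$. It is the only global extension of $q|_S$ which does not fork over $S$.
\end{enumerate}
\end{fact}

\begin{remark}\label{rem:swap}
Let $I=(x_t)_{t\in\R}$ be indiscernible and $O_1<u<O_2$, with $O_1,O_2$ open intervals. If $I_{O_1}+I_{O_2}$ is indiscernible over $x_u$, then $I$ is totally indiscernible. Indeed, moving one term from $O_1$ to $O_2$ shows that adjacent transpositions preserve the type of an increasing tuple.
\end{remark}

\subsection{Positions}

Let $I$ be indexed by $\R$, and let $c,r$ be as in Fact~\ref{fact:mnip}(3). Any increasing tuple from $I$ can be moved into a given neighbourhood of $r$ without changing its type over $c$. Hence, for an open interval $O$, the element $c$ cuts $I_O$ if and only if $r\in O$. So $r$ is unique. We call it the \emph{position} of $c$ and denote it by $\pi_I(c)$, or just $\pi(c)$. For $c\notin\Reg(I)$ we put $\pi(c)=\infty$. By triviality, $I_O$ is indiscernible over any set with no position in $O$.

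The next lemma is the widening of indiscernibles of \cite{Blu11,BL25}, with the positions recorded.

\begin{lemma}\label{lem:widen}
Let $I=(x_t)_{t\in\R}$ be $e$-indiscernible and $B$ a small set. There are elements $c_t$, for $c\in B\cap\Reg(I)$ and $t\in\R$, such that $c_{\pi(c)}=c$ and $(x_t,(c_t)_c)_{t\in\R}$ is indiscernible over $e\cup(B\setminus\Reg(I))$.
\end{lemma}
\begin{proof}
Work over $e\cup(B\setminus\Reg(I))$. By induction and compactness it is enough to add one element $c$, say of position $0$. For each $t$ choose $c'_t$ with $(c'_t,(x_{s+t})_s)\equiv(c,(x_s)_s)$. The type of $c'_t$ with an increasing tuple from $I$ depends only on how the indices compare with $t$. So these types are unchanged when we extract an indiscernible sequence from $(x_tc'_t)_t$. An automorphism takes the result to the required sequence.
\end{proof}

We call this \emph{widening $I$ by $B$}. Every order automorphism $\alpha$ of $\R$ is then induced by an automorphism of $\M$ which fixes $\acleq(e)$ and $B\setminus\Reg(I)$ and sends $x_t,c_t$ to $x_{\alpha(t)},c_{\alpha(t)}$. We call it a \emph{shift}. It fixes every element of $B$ whose position is fixed by $\alpha$.

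\begin{lemma}\label{lem:sym}
\begin{enumerate}
\item Let $(y_tz_t)_t$ be indiscernible. If a coordinate of some $z_t$ cuts $(y_t)_t$, then a coordinate of some $y_t$ cuts $(z_t)_t$.
\item If $c$ cuts an indiscernible sequence of tuples indexed by $\R$, then it cuts one of the coordinate sequences.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise $(z_t)_t$ is indiscernible over all the $y_s$. Let $\bar y,\bar y'$ be increasing tuples of the same length, and let $u$ exceed their indices. Then $\bar yz_t\equiv\bar yz_u\equiv\bar y'z_u\equiv\bar y'z_t$ for all $t$, a contradiction.

(2) Widen by $c$. By (1), a term of some coordinate sequence $K$ cuts $(c_t)_t$. By (1) again some $c_t$ cuts $K$, hence all of them do.
\end{proof}

The proof of the following lemma resembles the last step in the proof of \cite[Theorem 3.6]{Che26}.

\begin{lemma}\label{lem:transfer}
Let $I$ be indiscernible, and let $J$ be a sequence of singletons which is indiscernible over $I$ and whose terms cut $I$. Then $\Reg(J)\subseteq\Reg(I)$.
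\end{lemma}
\begin{proof}
Extending $J$ over $I$, we may assume that it is indexed by $\R$. Suppose that $c$ cuts $J$ but not $I$, and widen $J$ by $I\cup\{c\}$. Then $(c_t)_t$ is indiscernible over $I$, so no $c_t$ cuts $I$. By triviality, $I$ and $(c_t)_t$ are mutually indiscernible. By Lemma~\ref{lem:sym}, some term of $J$ cuts $(c_t)_t$. It also cuts $I$, contradicting dp-minimality.
\end{proof}

If $I$ is indexed by $\R$, we can apply the lemma to its intervals. So all elements of $\Reg(J)$ have the same position on $I$ as the terms of $J$.

\subsection{Cells}

\begin{definition}
A \emph{strand} is a nonconstant indiscernible sequence of singletons indexed by $\R$. It is \emph{unordered} if it is totally indiscernible, and \emph{ordered} otherwise.

A definable set $C\subseteq\M$ is a \emph{cell} if $\Reg(J)\subseteq C$ for every $\code C$-indiscernible strand $J$ in $C$. It is a cell \emph{over $e$} if also $\code C\in\acleq(e)$.
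\end{definition}

By extracting, it is enough to check the condition for the strands which are also indiscernible over some fixed small set.

\begin{lemma}\label{lem:cell}
Let $C$ be a cell over $e$, and let $I$ be a strand.
\begin{enumerate}
\item If $z\equiv^s_ez'$ are finite tuples from $C$ and $V$ is a finite set disjoint from $C$, then $z\equiv^s_{eV}z'$.
\item If $O$ is an open interval and $I_O$ is $e$-indiscernible, then $\pi^{-1}(O)$ is contained in $C$ or disjoint from $C$.
\item If $C$ contains infinitely many terms of $I$, then it contains $\pi^{-1}(O)$ for some open interval $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:sym}(2) and triviality, every $e$-indiscernible sequence of tuples from $C$ is $eV$-indiscernible.

(2) Suppose that $c\in C$ cuts $I_O$, and widen $I_O$ by $c$. The strand $(c_t)_t$ lies in $C$, and it is cut by a term of $I_O$. So $I_O$ lies in $C$, and then so does its region.

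(3) The set $C$ is defined over finitely many real parameters. One of the given terms has its index in an open interval free of their positions, so (2) applies.
\end{proof}

For a strong $1$-type $p$ over $e$, let $\Omega_e(p)$ be the union of the regions of all $e$-indiscernible strands in $p$. If $p$ is nonalgebraic, this set contains all realizations of $p$.

\begin{lemma}\label{lem:omega}
The set $\Omega_e(p)$ is a cell over $e$.
\end{lemma}
\begin{proof}
It is a union of strong types over $e$. Let $(c_t)_t$ be an $e$-indiscernible strand in it, cut by $d$. By extracting, there are $e$-indiscernible strands $J_t$ in $p$ such that $c_t$ cuts $J_t$ and $(c_tJ_t)_t$ is $e$-indiscernible.

Suppose that the $c_t$ do not cut the sequence $(J_t)_t$. By Lemma~\ref{lem:sym}(1) and triviality, $(c_t)_t$ is indiscernible over $J_0$. Then $d$ cuts $J_0$ by Lemma~\ref{lem:transfer}.

Otherwise the $c_t$ cut a coordinate sequence $K$ of $(J_t)_t$, which is an $e$-indiscernible strand in $p$. Widen $(c_tJ_t)_t$ by $d$. Some $c_t$ cuts both $(d_t)_t$ and $K$, so these two sequences are not mutually indiscernible. By triviality and Lemma~\ref{lem:sym}(1), the $d_t$ cut $K$. In particular $d$ does.
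\end{proof}

\section{Locality over finite sets}

\subsection{Ordered strands}

In this subsection $I=(x_t)_{t\in\R}$ is an ordered strand. We freely reindex it by order automorphisms of $\R$.

\begin{lemma}\label{lem:hull}
Let $O_1<O_2$ be open intervals. Then $c$ cuts $I_{O_1}+I_{O_2}$ if and only if $\pi(c)$ lies in the convex hull of $O_1\cup O_2$.
\end{lemma}
\begin{proof}
The only case to consider is $O_1<\pi(c)<O_2$. Shrinking $O_1$ and $O_2$, we may assume that $\pi(c)$ lies in an open interval $O$ between them. The sequence $I_O$ is indiscernible over $I_{O_1}+I_{O_2}$, and its terms cut the latter by Remark~\ref{rem:swap}. Now apply Lemma~\ref{lem:transfer}.
\end{proof}

The next lemma says that boundedly many terms determine the position approximately.

\begin{lemma}\label{lem:rigid}
If $g\in\Aut(\M)$ fixes $x_{-3},x_{-2},\ldots,x_4$ and $\pi(c)\in(0,1)$, then $\pi(gc)\in[-1,2]$.
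\end{lemma}
\begin{proof}
For $i\in\{-1,1,3\}$ let $J_i:=g(I_{(i,i+1)})$. These sequences are mutually indiscernible over $F:=\{x_{-3},\ldots,x_4,gc\}$. Moving them over $F$, we may assume that each is indiscernible over $I$. Then all terms of $J_i$ have the same position $r_i$ on $I$.

Let $i<j$. By Lemma~\ref{lem:hull}, a term $x_l$ with $l\in\{-3,\ldots,4\}$ cuts $J_i+J_j$ exactly when $i<l\leq j$. On the other hand, terms of $I$ in an open interval avoiding $r_i,r_j$ have the same type over $J_iJ_j$. Hence $\{r_i,r_j\}$ meets both $[i,i+1]$ and $[j,j+1]$. As the three intervals are pairwise disjoint, it follows that $r_i\in[i,i+1]$ for each $i$.

Let $J:=J_{-1}+J_1$. Over $J$, every $x_t$ with $t<-1$ has the type of $x_{-2}$, and every $x_t$ with $t>2$ has the type of $x_3$. So none of them cuts $J$, and $J$ is indiscernible over $I':=I_{(-1-\varepsilon,-1)}+I_{(2,2+\varepsilon)}$ for every $\varepsilon>0$. By Lemma~\ref{lem:hull}, the terms of $J$ cut $I'$ and $gc$ cuts $J$. By Lemma~\ref{lem:transfer}, $gc$ cuts $I'$. Thus $\pi(gc)\in(-1-\varepsilon,2+\varepsilon)$.
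\end{proof}

A \emph{frame} of a compact interval $W\subseteq\R$ (possibly a point) consists of six terms of $I$ with indices below $W$ and six with indices above $W$. Its \emph{span} is the open interval between its first and last index.

\begin{theorem}\label{thm:local}
Let $E$ be a frame of $W$ with span $O$, and let $u\in W$.
\begin{enumerate}
\item The cell $C_E:=\Omega_E(\stp(x_u/E))$ satisfies $\pi^{-1}(W)\subseteq C_E\subseteq\pi^{-1}(O)$.
\item Let $z\equiv^s_Ez'$ be finite tuples with all positions in $W$. Then $z\equiv^s_Vz'$ for every finite set $V$ with no position in $W$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We may assume that $E=\{x_{-5},\ldots,x_6\}$ and $W\subseteq(0,1)$. The first inclusion holds as $I_{(0,1)}$ is $E$-indiscernible. Let $c$ cut an $E$-indiscernible strand $J$ in $\stp(x_u/E)$. Choose $g\in\Aut(\M/E)$ with $gJ$ indiscernible over $I$. By Lemma~\ref{lem:rigid} the terms of $gJ$ have their position in $[-1,2]$, and by Lemma~\ref{lem:transfer} so does $gc$. Now apply Lemma~\ref{lem:rigid} to $g^{-1}$ and the terms $x_{-5},\ldots,x_{-2},x_3,\ldots,x_6$. This gives $\pi(c)\in[-3,4]$.

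(2) A shift fixing $z$ and $z'$ takes $E$ to a frame $E'$ of $W$ whose span contains no position of $V$. Then $z\equiv^s_{E'}z'$, and Lemma~\ref{lem:cell}(1) applies to $C_{E'}$.
\end{proof}

\begin{definition}
Finite tuples $z,z'$ from $\Reg(I)$ are \emph{locally equivalent}, written $z\sim z'$, if $z\equiv^s_Ez'$ for a frame $E$ of an interval containing all their positions. Finite sets are locally equivalent if they have locally equivalent enumerations.
\end{definition}

By Theorem~\ref{thm:local}(2) the choice of the interval and frame is irrelevant, so $\sim$ is an equivalence relation.

\begin{remark}\label{rem:local}
\begin{enumerate}
\item If we widen $I$ by $z$, then every shift of $z$ is locally equivalent to $z$. So each class has a representative with all positions in any given open interval.
\item A \emph{double frame} $D$ of $W$ is a frame of $W$ together with a frame of the closure of its span. If $z$ has its positions in $W$ and $z'\equiv^s_Dz$, then $z'\sim z$ by Lemma~\ref{lem:rigid}.
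\item If $z\sim z'$ and $y$ is a finite tuple from $\Reg(I)$, then $zy\sim z'y'$ for some $y'$. To see this, take a double frame of an interval containing the positions of $z,z',y$, and use Theorem~\ref{thm:local}(2) and (2).
\end{enumerate}
\end{remark}

The following is an analogue of the familiar fact that the union of two overlapping Jordan sets is a Jordan set.

\begin{lemma}\label{lem:absorb}
Let $I,I'$ be ordered $e$-indiscernible strands. If $A\subseteq\Reg(I)$ and $A'\subseteq\Reg(I')$ are finite and intersect, then $A\cup A'$ lies in the region of an $e$-conjugate of $I$ or of $I'$.
\end{lemma}
\begin{proof}
Suppose that $\Reg(I)\supseteq\pi_{I'}^{-1}(O)$ for an open interval $O$. A shift of $I'$ fixes $A\setminus\Reg(I')$ and moves the rest of $A\cup A'$ into $\pi_{I'}^{-1}(O)$. So it moves $A\cup A'$ into $\Reg(I)$, and we are done. The same holds with $I$ and $I'$ interchanged.

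Let $a\in A\cap A'$ and $r:=\pi_{I'}(a)$. If some frame $E$ of $\pi_I(a)$ in $I$ has no element of position $r$ on $I'$, then $C_E\supseteq\pi_{I'}^{-1}(O)$ for a neighbourhood $O$ of $r$, by Lemma~\ref{lem:cell}(2). Otherwise infinitely many terms of $I$ have position $r$ on $I'$. They lie in $C_{E'}\subseteq\Reg(I')$, where $E'$ is a frame of $r$ in $I'$, and we conclude by Lemma~\ref{lem:cell}(3).
\end{proof}

\subsection{Unordered strands}

\begin{lemma}\label{lem:pairwise}
Let $q$ be a generically stable $S$-invariant type. If $x_i\models q|_{Sx_j}$ for all $i\neq j$, then $(x_i)_i$ is a Morley sequence of $q$ over $S$.
\end{lemma}
\begin{proof}
Fix $i$, and let $b$ be a finite tuple of the other terms. Then $b\ind_Sx_i$ by Fact~\ref{fact:forking}(1). So some infinite Morley sequence of $q$ over $S$ through $x_i$ is $Sb$-indiscernible. Its average is $q$, hence $x_i\models q|_{Sb}$.
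\end{proof}

We call the sets $\pi_I^{-1}(t)$, for $t\in\R$, the \emph{blocks} of a strand $I$.

\begin{proposition}\label{prop:blocks}
Let $I=(x_t)_t$ be an unordered strand and $q=\Av(I)$.
\begin{enumerate}
\item The type $q$ is invariant over any four terms of $I$.
\item Suppose that $q$ is $S$-invariant and $I_O$ is $S$-indiscernible for an open interval $O\ni t$. Then $\pi^{-1}(t)=\{c:x_t\nind_Sc\}$.
\item Every block of $I$ is a cell, definable over five terms of $I$.
\item Every widening of $I$ is totally indiscernible.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $g$ fix four terms, and let $J$ be a Morley sequence of $q':=gq$ over $I\cup gI$. Then $gI+J$ is totally indiscernible with average $q'$. So $q'$ is $J$-invariant, and $x_i\models q'|_{Jx_j}$ for any two of the four terms. All terms of $J$ have the same position on $I$, so two of the four indices lie in an open ray $O$ avoiding it. As $I_O$ is $J$-indiscernible, we get $x_s\models q'|_{Jx_t}$ for all $s\neq t$ in $O$. By Lemma~\ref{lem:pairwise}, $I_O$ is a Morley sequence of $q'$. Hence $q'=\Av(I_O)=q$.

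(2) Note that $x_t\ind_Sc$ if and only if $x_t\models q|_{Sc}$. This holds if $\pi(c)\neq t$, since then $I$ is $Sc$-indiscernible near $t$. Suppose that $\pi(c)=t$. Each of the two halves of $I_{O\setminus\{t\}}$ is indiscernible over $Scx_t$ and the other half, so it is a Morley sequence of $q$ over this set. If $x_t\models q|_{Sc}$, then $I_O$ is a Morley sequence of $q$ over $Sc$. This is impossible, as $c$ cuts $I_O$.

(3) Definability follows from (1) and (2). The block is a cell by Lemma~\ref{lem:transfer}, applied to the strands in it which are indiscernible over $I$.

(4) Let $(Y_t)_t$ be a widening, and let $K$ be its restriction to $(-2,-1)\cup(1,2)$. By Remark~\ref{rem:swap} it is enough to show that no coordinate $c_0$ of $Y_0$ cuts $K$. Suppose that one does. The sequence $(c_t)_{|t|<1}$ is indiscernible over $K$, and by Lemma~\ref{lem:sym} it is cut by some $x_t$ with $|t|<1$. By Lemma~\ref{lem:transfer} this $x_t$ cuts $K$. The terms $x_s$ with $s>2$ do not cut $K$. So two different types over $K$ are each realized by infinitely many terms of $I$, contradicting Fact~\ref{fact:gs}(1).
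\end{proof}

\begin{lemma}\label{lem:ascent}
Let $J$ be an $e$-indiscernible strand. Then $\Reg(J)\subseteq\Reg(I)$ for some $e$-indiscernible strand $I$ which is either ordered, or unordered with $\acleq(e)$-invariant average.
\end{lemma}
\begin{proof}
Suppose that $J$ is unordered and $q:=\Av(J)$ is not $\acleq(e)$-invariant. Then $q$ distinguishes two terms of some $e$-indiscernible sequence $K$. Let $J^*$ be a Morley sequence of $q$ over $eJK$, so $J^*\equiv_eJ$. Its terms cut $K$, hence they cut a coordinate strand of $K$. By Lemma~\ref{lem:transfer}, $\Reg(J^*)$ lies in one block of this strand. Conjugating, we see that $\Reg(J)$ lies in a block of an $e$-indiscernible strand.

If the lemma fails, we can iterate this. We get unordered $e$-indiscernible strands $J=J_0,J_1,\ldots$ with $\Reg(J_i)$ contained in a block $B_i$ of $J_{i+1}$. Shifting $J_{i+1}$, we find $J^i\equiv_eJ$ whose region lies in another block of $J_{i+1}$. Thus $B_i\subseteq B_{i+1}$ and $\Reg(J^i)\subseteq B_{i+1}\setminus B_i$. In particular, the terms of $J^i$ do not cut $J^j$ for $j\neq i$. By Proposition~\ref{prop:blocks}(3) and $\omega$-categoricity, we may pass to a subsequence on which $B_i=\varphi(\M,d_i)$ for a single formula $\varphi$.

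Extract an $e$-indiscernible sequence $(d'_t,K^t)_{t\in\R}$ from $(d_i,J^i)_i$, and let $y_t$ be the term of $K^t$ with index $0$. Then $\varphi(y_s,d'_t)$ holds exactly when $s<t$, so the strand $I:=(y_t)_t$ is ordered. The strand $K^0$ is indiscernible over $I':=I_{<-1}+I_{>1}$, and its term $y_0$ cuts $I'$ by Lemma~\ref{lem:hull}. Hence $\Reg(K^0)\subseteq\Reg(I)$ by Lemma~\ref{lem:transfer}. As $K^0\equiv_eJ$, this is a contradiction.
\end{proof}

\subsection{Decomposition of a cell}

\begin{theorem}\label{thm:decomp}
Let $X$ be a cell over $e$ and $S:=\acleq(e)$. Then $X\setminus\acl(e)$ is a finite union of cells $\Omega$ over $e$, each of one of the following two kinds.
\begin{enumerate}
\item[(a)] Every finite subset of $\Omega$ lies in the region of an ordered $e$-indiscernible strand.
\item[(b)] For some nonalgebraic generically stable $S$-invariant $1$-type $q$, the set $\Omega$ is the union of the cells $B(x):=\{c:x\nind_Sc\}$ for $x\models q|_S$. Any two of these are equal or disjoint. If $B(x_1),\ldots,B(x_m)$ are distinct, then $x_1,\ldots,x_m$ is a Morley sequence of $q$ over $S$.
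\end{enumerate}
\end{theorem}
\begin{proof}
First let $q$ be any type as in (b). We check that $\Omega_q:=\Omega_e(q|_S)$ is of kind (b). By Proposition~\ref{prop:blocks}, $B(x)$ is the block of $x$ in any Morley sequence of $q$ through $x$, and it is a cell. If $x\ind_Sx'$, then $x,x'$ lie on a common Morley sequence, so $B(x)\cap B(x')=\emptyset$. Otherwise also $x'\nind_Sx$, and $B(x)=B(x')$ by Fact~\ref{fact:forking}(2). The last assertion of (b) now follows from Lemma~\ref{lem:pairwise}. Consequently, an $e$-indiscernible strand in $q|_S$ either is a Morley sequence of $q$, or lies in a single $B(x)$ and is indiscernible over its code. In both cases its region is covered by the sets $B(x)$.

Now let $p$ be one of the finitely many nonalgebraic strong types over $e$ in $X$. Suppose that $p$ lies in some $\Omega_q$. Then an element of $X$ cuts a Morley sequence of $q$. By Lemma~\ref{lem:cell}(2) this sequence lies in $X$, so $\Omega_q\subseteq X$.

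Otherwise, we take $\Omega:=\Omega_e(p)\subseteq X$. By Lemma~\ref{lem:ascent}, the region of every $e$-indiscernible strand in $p$ lies in the region of an ordered $e$-indiscernible strand, as the other alternative would put $p$ in some $\Omega_q$. Any two realizations of $p$ are connected by a finite chain of $e$-indiscernible strands. So any two elements of $\Omega$ are connected by a chain of pairs, each lying in the region of an ordered $e$-indiscernible strand. By Lemma~\ref{lem:absorb} and induction, $\Omega$ is of kind (a).
\end{proof}

\section{Existence of the growth constant}

Let $\lambda:=\liminf f_n^{1/n}$. For an ordered strand $I$, let $w_n(I)$ be the number of local equivalence classes of subsets of $\Reg(I)$ with at most $n$ elements. It is finite by Remark~\ref{rem:local}(1). We bound it by concatenation, in the manner of Fekete's lemma.

\begin{lemma}\label{lem:lower}
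For every ordered strand $I$ and every $n$, we have $w_n(I)\leq2(n+2)^2\lambda^{n+2}$.
\end{lemma}
\begin{proof}As $I$ is ordered, an adjacent transposition changes the type of some increasing tuple. So there is $\ell\geq6$, independent of $m$, such that $x_sx_t\not\equiv_Px_tx_s$ for all $1\leq s<t\leq2m$, where
\[
 P:=(x_{1-\ell},\ldots,x_0,x_{2m+1},\ldots,x_{2m+\ell}).
\]
Given a sequence of $m$ classes, represent the $i$th one by a set $A_i$ with all positions in $(2i-1,2i)$. Form the set
\[
 A:=P\cup\{x_1,\ldots,x_{2m}\}\cup A_1\cup\dots\cup A_m,
\]
and mark in it the tuple $P$ and the subset $\{x_1,\ldots,x_{2m}\}$. It has at most $N:=m(n+2)+2\ell$ elements.

Suppose that an automorphism $g$ takes one such marked set $A$ to another one $A'$. By the choice of $\ell$, it fixes each of $x_1,\ldots,x_{2m}$. By Lemma~\ref{lem:rigid} the positions of $gA_i$ lie in $[2i-2,2i+1]$, so $gA_i=A'_i$. Let $k$ be the number of orbits of $\Aut(\M/\acleq(P))$ on sets with at most $n$ elements; it does not depend on $m$. The classes of the $A'_i$ are determined by the $A_i$ and by the permutation which $g$ induces on these $k$ orbits. So at most $k!$ sequences of classes give the same orbit of marked sets. Using Fact~\ref{fact:growth}(1), we get
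\[
 w_n(I)^m\leq k!\,N^{2\ell}\binom N{2m}(N+1)f_N.
\]
Take $m$th roots and let $m\to\infty$. The standard estimate for binomial coefficients gives $\limsup_m\binom N{2m}^{1/m}\leq2(n+2)^2$. As $f_N$ is nondecreasing and $N$ runs through an arithmetic progression, $\liminf_mf_N^{1/m}=\lambda^{n+2}$.
\end{proof}

\begin{theorem}\label{thm:limit}
For every oligomorphic permutation group $G$, the limit $\gamma(G)=\lim f_n(G)^{1/n}$ exists in $[1,\infty]$.
\end{theorem}
\begin{proof}
We may assume that $\lambda<\infty$, so $T$ is monadically NIP by Fact~\ref{fact:growth}(2). For an $\acleq(e)$-definable set $X$, let $w_n(X/e)$ be the number of orbits of $\Aut(\M/\acleq(e))$ on the subsets of $X$ with at most $n$ elements. Put $\delta(X/e):=\limsup w_n(X/e)^{1/n}$. As $f_n\leq w_n(\M/\emptyset)$, it is enough to show that $\delta(\M/\emptyset)\leq\lambda$.

Suppose that $X$ is a cell over $e$ with $\delta(X/e)>\lambda$. If $\Omega$ is a cell over $e$ and $Y$ is $\acleq(e)$-definable, then Lemma~\ref{lem:cell}(1) gives
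\[
 w_n(Y/e)\leq\sum_{j\leq n}w_j(\Omega/e)\,w_{n-j}\bigl((Y\setminus\Omega)/e\bigr).
\]
Since $X\cap\acl(e)$ is finite, one of the cells $\Omega$ in Theorem~\ref{thm:decomp} has $\delta(\Omega/e)>\lambda$.

Assume that $\Omega$ is of kind (a). Then each finite $A\subseteq\Omega$ lies in a cell $C_E$ of some ordered $e$-indiscernible strand. This cell is determined by the $13$-tuple $(E,x_u)$, which has one of finitely many strong types over $e$. So there are ordered $e$-indiscernible strands $I_1,\ldots,I_k$ such that every finite $A\subseteq\Omega$ can be moved over $\acleq(e)$ into some $\Reg(I_j)$. By Theorem~\ref{thm:local}(2), locally equivalent tuples in $\Reg(I_j)$ have the same strong type over $e$. Hence $w_n(\Omega/e)\leq\sum_jw_n(I_j)$, and $\delta(\Omega/e)\leq\lambda$ by Lemma~\ref{lem:lower}. This is a contradiction.

So $\Omega$ is of kind (b). Let $(x_t)_{t\in\R}$ be a Morley sequence of $q$ over $\acleq(e)$, and put $B:=B(x_0)$ and $e':=e\code B$. Choose one representative for each orbit of $\Aut(\M/\acleq(e'))$ on the nonempty finite subsets of $B$. Widen the sequence by the union of the representatives, so that each of them has a copy in each $B(x_t)$.

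Let $A\subseteq\Omega$ be finite. Moving $A$ over $\acleq(e)$, we may assume that the cells $B(x)$ which it meets are $B(x_1),\ldots,B(x_m)$. By Lemma~\ref{lem:cell}(1), we can replace the sets $A\cap B(x_i)$ by copies of representatives, one at a time, without changing the orbit of $A$. By Proposition~\ref{prop:blocks}(4), the orbit then depends only on the multiset of representatives used. These multisets are counted, according to their total size, by $\prod_{j\geq1}(1-z^j)^{-v_j}$ with $v_j\leq w_j(B/e')$. The product converges for $|z|<1/\delta(B/e')$. Hence $\delta(B/e')\geq\delta(\Omega/e)>\lambda$. Note also that $B\subsetneq X$, and that $\code B\in\acleq(eb)$ for every $b\in B$.

If $\delta(\M/\emptyset)>\lambda$, we can iterate this step. We get nonempty definable sets $B_1\supsetneq B_2\supsetneq\cdots$ with $\code{B_{i+1}}\in\acleq(\code{B_1},\ldots,\code{B_i},b)$ for every $b\in B_{i+1}$. By saturation, some $b$ lies in all of them. Then every $B_i$ is a union of strong types over $b$. There are only finitely many of these, a contradiction.
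\end{proof}

\section{Primitive groups}

Let $t_n$ be the number of rooted binary trees with $n$ leaves, up to isomorphism. Then $t_n^{1/n}\to\tau=2.483\ldots$ \cite{Ott48}, and $\tau$ is the growth constant of the primitive group of the homogeneous binary branching $C$-relation \cite{Cam87}.

To define the dense local order $S(2)$, colour $\Q$ with two dense colours. For $a<b$, put $a\to b$ if $a,b$ have the same colour, and $b\to a$ otherwise. Let $\Aut^{\pm}(S(2))$ be the group of permutations which preserve all arrows or reverse all arrows. The groups $\Aut(S(2))$ and $\Aut^\pm(S(2))$ are primitive and have growth constant $2$ (see \cite[Section 3.3]{Cam90} and \cite{Sim18}).

\begin{theorem}\label{thm:primitive}
Let $G$ be a closed primitive oligomorphic group on a countably infinite set. If $\gamma(G)<\tau$, then $G$ is highly homogeneous, or it is isomorphic as a permutation group to $\Aut(S(2))$ or $\Aut^\pm(S(2))$. In particular, the three smallest growth constants of primitive oligomorphic groups are $1$, $2$ and $\tau$.
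\end{theorem}

By Fact~\ref{fact:growth}, we may assume that $T$ is monadically NIP and unstable. Then there is an ordered strand (see \cite[Lemma 5.6]{Che26}). The theorem will follow from Propositions~\ref{prop:tree} and~\ref{prop:circle}, which distinguish whether or not all points can be pulled apart along this strand.

\subsection{Fibres}

\begin{definition}
Let $I$ be an ordered strand. For $a,b\in\Reg(I)$ we write $a\approx b$ if $\pi(a')=\pi(b')$ whenever $a'b'\sim ab$. By Remark~\ref{rem:local}(3) this is an equivalence relation. Its classes are the \emph{fibres} of $I$.
\end{definition}

By Remark~\ref{rem:local}(1), the fibres of $I_O$ for an open interval $O$ are the fibres of $I$ with position in $O$.

\begin{lemma}\label{lem:fibre}
Let $I$ be an ordered strand.
\begin{enumerate}
\item Let $A$ be a finite set, and let $z$ enumerate $A\cap\Reg(I)$. Some automorphism fixing $A\setminus\Reg(I)$ takes $z$ to a tuple $z'\sim z$ in which elements of different fibres have different positions. It can be chosen to preserve the strict inequalities between the positions of $z$.
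\item If a cell over a finite set $E\subseteq\M$ contains some but not all elements of a fibre $X$, then $E$ meets $X$.
\item Let $X$ be the fibre of $a$ and $D$ a double frame of $\pi(a)$. Then $X$ is a cell over $Da$. Any $D$-indiscernible sequence of singletons with two terms in $X$ lies in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Among the tuples $z'\sim z$ which preserve the strict inequalities, take one with as many positions as possible. Suppose that its subtuple $y$ at some position $t$ meets two fibres. Let $W$ be a compact neighbourhood of $t$ containing no other position of $z'$. By Remark~\ref{rem:local}, some $y'\sim y$ has at least two positions, all in $W$. By Theorem~\ref{thm:local}(2), replacing $y$ by $y'$ does not change the local equivalence class of $z'$. This contradicts maximality. The same theorem shows that $z$ and $z'$ have the same type over $A\setminus\Reg(I)$.

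(2) Let the cell contain $a\in X$ but not $b\in X$, and suppose that $E\cap X=\emptyset$. By (1) we can move $E,a,b$ so that no element of $E$ has the common position of $a$ and $b$. This contradicts Lemma~\ref{lem:cell}(2).

(3) By Remark~\ref{rem:local}(2), if $b,c\in X$ and $b'c'\equiv^s_Dbc$, then $b'\approx c'$. This gives the last assertion, and shows that $X$ is a union of strong types over $Da$.

Let $c$ cut a $Da$-indiscernible strand in $X$, and let $y,z$ be increasing tuples from it with different types over $c$. As $y\sim z$, Theorem~\ref{thm:local}(2) gives $\pi(c)=\pi(a)$. If $a'c'\sim ac$, choose $y',z'$ with $a'c'y'z'\sim acyz$. Then $y'\sim z'$, both tuples lie in the fibre of $a'$, and they have different types over $c'$. So again $\pi(c')=\pi(a')$. Thus $c\in X$.
\end{proof}

The next lemma shows that a fibre of one strand cannot behave like a segment of another one.

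\begin{lemma}\label{lem:segment}
Let $K=(y_t)_t$ and $I$ be ordered strands with $y_4,y_5\notin\Reg(I)$. Then no fibre of $I$ contains $y_3$ and exactly one of $y_1,y_2$.
\end{lemma}
\begin{proof}
Suppose that $X$ is such a fibre, of position $0$, and let $y\in\{y_1,y_2\}\cap X$. Restricting $I$ to an interval, we may assume that $y_1,\ldots,y_5$ have position $0$ or $\infty$ on it. The halves $I_{<0}$ and $I_{>0}$ are then mutually indiscernible over $x_0y_1\ldots y_5$. Moving $I$ over this set, we may assume that each half is indiscernible over $K$, so that its terms have a single position on $K$. Call these two positions \emph{special}.

Let $D$ be a double frame of $0$ in $I$. Then $X$ is a cell both over $Dy$ and over $Dy_3$. By Lemma~\ref{lem:cell}(2), every non-special index has a neighbourhood $O$ with $\pi_K^{-1}(O)$ contained in $X$ or disjoint from $X$. Hence the same holds for every open interval $O$ without special points. It follows that one special position $r$ lies in $[1,2]$ and the other one, $u$, lies in $[3,4]$. Reversing $I$ if necessary, assume that $I_{>0}$ has position $r$ and $I_{<0}$ has position $u$.

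Let $E$ be a frame of $[-1,1]$ in $I$. Since $y_5\notin C_E$, Lemma~\ref{lem:cell}(2) shows that $C_E\supseteq X$ is disjoint from $\pi_K^{-1}(u,\infty)$. Every frame of $3$ in $K$ with small span gives a cell containing $y_3$ but not $y$, so it meets $X$ by Lemma~\ref{lem:fibre}(2). Thus $X$ contains a term of $K$ with index in $(r,u)$, and therefore $X\supseteq\pi_K^{-1}(r,u)$.

Widen $K$ by the terms of $I$, and take a shift $\sigma$ which fixes all indices $\leq2$ and moves $u$ to some $u'>u$. It fixes $I_{>0}$ pointwise. The terms of $\sigma I_{<0}$ have position $u'$ on $K$, so they lie outside $C_E$ and do not cut $J:=I_{(-1,1)}$. Hence $J$ is indiscernible over $\sigma I_{<0}\cup I_{>1}$. This set contains a double frame of $0$ in $\sigma I$.

The fibre $\sigma X$ of $\sigma I$ contains $\pi_K^{-1}(r,u')$, so it contains the terms of $J$ with negative index. The terms of $J$ with positive index are terms of $\sigma I$ with nonzero index, so they are not in $\sigma X$. This contradicts Lemma~\ref{lem:fibre}(3).
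\end{proof}

\subsection{Nontrivial fibres and trees}

A finite set of leaves in $\{0,1\}^h$ spans a rooted binary tree, obtained by suppressing the vertices with one child, and it is ordered lexicographically. We call the isomorphism type of this ordered tree the \emph{shape} of the set.

\begin{fact}[{\cite{Deu75}, see also \cite{Bo15}}]\label{fact:ramsey}
Given shapes $s,s'$ and a finite number of colours, the following holds for all large $h$. For every colouring of the subsets of $\{0,1\}^h$ of shape $s$, there is a subset of shape $s'$ all of whose subsets of shape $s$ have the same colour.
\end{fact}

\begin{proposition}\label{prop:tree}
If $G$ is primitive and an ordered strand $I$ has a fibre $X$ with at least two elements, then $\gamma(G)\geq\tau$.
\end{proposition}
\begin{proof}
Having the same position on every conjugate of $I$ is an invariant equivalence relation, and it is not universal. So it is equality. Hence there are $a,b\in X$ and a conjugate $I'$ of $I$ with $\pi_{I'}(a)\in\R$ and $\pi_{I'}(b)\neq\pi_{I'}(a)$. By Lemma~\ref{lem:fibre}(2), every frame of $\pi_{I'}(a)$ in $I'$ with small span meets $X$. By Lemmas~\ref{lem:fibre}(3) and~\ref{lem:cell}(3), $X$ contains $\pi_{I'}^{-1}(O)$ for an open interval $O$. Thus $X$ contains the regions of two conjugates of $I$, disjoint from each other.

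Call a conjugate of the pair $(I,X)$ a \emph{copy}. By iteration we get copies $(I_\eta,X_\eta)$, for $\eta\in\{0,1\}^{<\omega}$, such that $\Reg(I_{\eta0})$ and $\Reg(I_{\eta1})$ are disjoint subsets of $X_\eta$. Given $h$, identify each leaf $\eta\in\{0,1\}^h$ with some element of $X_\eta$. Then:
\begin{itemize}
\item[$(*)$] for each set $U$ of leaves there is a copy $(I',X')$ such that $U\subseteq X'$ and $\Reg(I')$ contains no leaf outside the subtree rooted at the meet of $U$.
\end{itemize}

A \emph{comb} is a lexicographically monotone sequence of leaves in which each term lies outside the subtree rooted at the meet of the previous ones. By Fact~\ref{fact:ramsey} and $\omega$-categoricity, there are types $p^+,p^-$ and sets of leaves spanning complete binary trees of arbitrarily large height, in which all increasing combs of length $5$ realize $p^+$ and all decreasing ones realize $p^-$. Extracting from long combs, we see that each of $p^+,p^-$ is the type of five terms of a strand. By $(*)$, every initial segment of a comb is cut out by a conjugate of $X$. These conjugates are uniformly definable, so both strands are ordered by Fact~\ref{fact:gs}(1).

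Fix $n$ and take such a set of leaves of height $n+4$. Let $L$ consist of its leaves below the vertex $0011$. Let $P$ consist of one leaf below each of the vertices $1$, $01$, $000$ and $0010$. Write $R(a,b,c)$ if some copy $(I',X')$ satisfies $a,b\in X'$, $c\notin X'$ and $P\cap\Reg(I')=\emptyset$. This relation is $P$-invariant.

Let $a,b,c\in L$ be distinct, with $c$ outside the subtree rooted at the meet of $a$ and $b$. Then $R(a,b,c)$ holds by $(*)$. There is a comb $y_1,\ldots,y_5$ with $\{y_1,y_2\}=\{a,b\}$, $y_3=c$ and $y_4,y_5\in P$. So $R(a,c,b)$ and $R(b,c,a)$ both fail by Lemma~\ref{lem:segment}. Hence $R$ determines the unordered rooted tree spanned by any subset of $L$. Every binary tree with $n$ leaves is spanned by such a subset, so $\Aut(\M/P)$ has at least $t_n$ orbits on $n$-element sets disjoint from $P$. Thus $f_{n+4}\geq t_n/(n+4)^4$.
\end{proof}

\subsection{Trivial fibres and circles}

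A related passage from local linear orders to a circle appears in \cite{Sim18}, for growth below $2^n$.

\begin{proposition}\label{prop:circle}
Let $G$ be as in Theorem~\ref{thm:primitive}, and let $I$ be an ordered strand whose fibres are singletons. Then the conclusion of that theorem holds for $G$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:absorb} and transitivity, lying together in the region of a conjugate of $I$ is an invariant equivalence relation. It is not equality, so it is universal. By the same lemma, every finite set lies in the region of a conjugate of $I$.

Call the local equivalence classes of singletons \emph{colours}, and let $k$ be their number. The terms of $I$ have the same colour, which we call $0$. A \emph{chart} on a finite set $A$ is a linear order and a colouring induced by an elementary map $A\to\Reg(I)$ whose values have distinct positions. Charts have the following properties.
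\begin{enumerate}
\item[(i)] Every finite set has a chart, and every finite coloured linear order occurs as a chart.
\item[(ii)] Every isomorphism between charts is elementary.
\item[(iii)] Let $a<b$ in a chart on $A$, and let $V\subseteq A\setminus[a,b]$. If $a,b$ have the same colour, then $a\equiv^s_Vb$. The converse holds if $V$ has six elements of colour $0$ on each side of $[a,b]$.
\item[(iv)] Two charts on the same set induce the same cyclic order, up to reversal.
\end{enumerate}

Property (i) follows from Lemma~\ref{lem:fibre}(1) and Remark~\ref{rem:local}(1). For (ii), shift so that corresponding elements have equal positions, and replace them one at a time using Theorem~\ref{thm:local}(2). That theorem also gives the first part of (iii). For the converse, (ii) allows us to assume that the twelve elements form a frame.

For (iv), we may assume that $A$ has distinct finite positions on $I$ and on a conjugate $I'$. Let $a,b\in A$ be adjacent on $I'$. Choose $6(|A|+2)$ terms of $I'$ just before this pair and as many just after it. By Lemma~\ref{lem:fibre}(1) we may assume that none of them shares its position on $I$ with an element of $A$. Then six terms from the first group lie in a single gap of $A$ on $I$, or all have position $\infty$, and likewise for the second group. These twelve terms form a frame $E$ in $I'$ with $C_E\cap A=\{a,b\}$. The two gaps divide $A$ into at most three intervals, and by Lemma~\ref{lem:cell}(2) the set $\{a,b\}$ is a union of some of them. So $a,b$ are cyclically adjacent on $I$, which proves (iv).

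By (i) and (iv) we have $w_n(I)\geq k^n/2n$. So $k\leq\gamma(G)<3$ by Lemma~\ref{lem:lower}. If $k=1$, then $G$ is highly homogeneous by (i) and (ii). From now on let $k=2$.

By compactness, the countable model $M$ has a linear order and a colouring which restrict to a chart on every finite subset. We claim that both colours are dense. Let $a<b$ in $M$. By (i), (ii) and $\omega$-saturation, there is a finite set $F\subseteq M$ containing $a,b$, with a chart in which the colours along each of the two arcs between $a$ and $b$ form the word $0^6\,0\,1\,0^6$. By (iv), one of these arcs is $F\cap(a,b)$. Its two middle elements have different strong types over the rest of $F$, by (iii). By (iii) again, they have different colours in $M$.

Any element of a chart can be shifted while the others stay fixed, so algebraic closure is trivial. Hence deleting the endpoints of $M$, if there are any, leaves an elementary submodel. We may therefore assume that $M$ is $\Q$ with two dense colours. By (ii), $G=\Aut(M)$ contains the group $H$ of permutations preserving the order and the colours.

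By (iv), every $g\in G$ preserves or reverses the cyclic order of $\Q$. So either $g$ is monotone, or it is monotone on the two sides of an irrational cut, which it takes to the cut at infinity. By (iii), $a<b$ have the same colour if and only if $a\equiv^s_Vb$ for all finite $V\subseteq M\setminus[a,b]$. Hence a monotone $g$ preserves the colours or swaps them, and a non-monotone $g$ does so on each side of its cut. Call $g$ \emph{twisted} if it swaps the colours on exactly one side.

Some element of $G$ is twisted, since otherwise $G$ would preserve the partition into colours. The group $H$ is transitive on the irrational cuts. So for any non-monotone $g,g'\in G$ there is $h\in H$ with $g'hg^{-1}$ monotone, and it follows that all non-monotone elements are twisted. By the definition of $S(2)$, the subgroup $G^+$ preserving the cyclic order then preserves all arrows, and the other elements of $G$ reverse all arrows. It remains to show that $G^+=\Aut(S(2))$.

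If $g$ is twisted and $h\in H$ moves its cut, then $ghg^{-1}$ is a twisted element of $G^+$. Replacing it by its inverse if necessary, we get an element of $G^+$ which moves an initial segment to the end and swaps the colours exactly on that segment. Composing with $H$, we can perform this operation on any initial segment of a given finite set, including the whole set. So $G^+$ can move a finite set in such a way that a chosen element becomes the least one and has colour $0$. After that, the arrows at this element determine all colours, and the colours and arrows determine the order. Hence every isomorphism between finite subtournaments of $S(2)$ extends to an element of $G^+$. As $G^+$ is closed, it equals $\Aut(S(2))$.
\end{proof}

This completes the proof of Theorem~\ref{thm:primitive}.

\section{A decreasing sequence of growth constants}\label{sec:example}

\begin{proposition}
The set of finite growth constants of oligomorphic groups is not well ordered.
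\end{proposition}
\begin{proof}
The group $\Z_3^d\rtimes S_d$ acts on $d$ disjoint triples. Let $H_d$ be its subgroup of index $3$ consisting of the elements whose first component has coordinate sum $0$. Let $F_d(z)$ be the polynomial counting the orbits of $H_d$ on subsets, by size. The orbits of $G_d:=H_d\wr\Aut(\Q,<)$ on finite sets correspond to finite sequences of $H_d$-orbits of nonempty sets. So they are counted by $1/(2-F_d(z))$, and $\gamma(G_d)=1/z_d$, where $z_d$ is the positive solution of $F_d(z)=2$.

The orbits of $\Z_3^d\rtimes S_d$ on subsets correspond to the partitions with at most $d$ parts, each part being at most $3$. Without the bound on the number of parts, such partitions are counted by
\[
 F(z):=\frac1{(1-z)(1-z^2)(1-z^3)}.
\]
Let $0<z\leq0.4$. The partitions with exactly $j$ parts contribute at most $z^j/((1-z)(1-z^2))\leq2z^j$ to $F(z)$. So those with more than $d$ parts contribute at most $\frac43z^d$.

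When we pass to $H_d$, only the orbits of sets meeting all $d$ triples can split, each into at most three orbits. The orbit of the transversals does split into three. Hence
\[
 \tfrac23z^d\leq F_d(z)-F(z)\leq4z^d.
\]
As $F(0.4)>2$, there is $z_\infty\in(0,0.4)$ with $F(z_\infty)=2$. The inequalities give $z_d<z_\infty$ and $z_d\to z_\infty$. So the constants $\gamma(G_d)$ converge to $1/z_\infty=2.62\ldots$ and are strictly larger than it. They therefore have a strictly decreasing subsequence.
\end{proof}

\end{document}
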